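\documentclass[10pt]{amsart}
\usepackage{amssymb,amsfonts}

\newcommand{\z}{\mathbb{Z}}
\newcommand{\re}{\mathbb{R}}
\newcommand{\cx}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Wr}{\operatorname{Wr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[A Shapiro theorem for quantum Schubert calculus]{A Shapiro theorem for the
quantum Schubert calculus of the Grassmannian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{MSC: 14N35 (primary); 14N15, 14P99, 20C08 (secondary).}

\begin{abstract}
We attach a Wronskian to each rational curve in the Grassmannian. We prove that the
curve is real if the zeros of its Wronskian are real, and totally positive if they are
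negative. This extends theorems of Mukhin--Tarasov--Varchenko and Karp--Purbhoo from
degree zero to every degree, and gives explicit quantum Schubert problems with only
real solutions. The proof identifies the solutions with the joint eigenvalues of sums
of orthogonal projections, acting on a representation of the Hecke algebra at a root
of unity.
\end{abstract}
\maketitle

\section{Introduction}

Let $X=Gr(p,m)$ be the Grassmannian of $p$-planes in $\cx^m$, with $m\geqslant 3$ and
$0<p<m$. The quantum cohomology of $X$ counts the maps $\pp^1\to X$ which send given
points into given Schubert varieties. These numbers are well understood, even
equivariantly: there are presentations and Giambelli formulae \cite{Be,Mi}, and a
positive rule \cite{Bu}. In this paper we study the curves which are being counted. For
an explicit family of Schubert problems we give a formula for the solutions, and we
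deduce that all of them are real.

In degree zero the model for such a statement is the conjecture of B.~and M.~Shapiro,
proved by Mukhin, Tarasov and Varchenko \cite{MTV1}: a space of polynomials whose
Wronskian has only real zeros is defined over $\re$. We prove a theorem of this kind for
curves of any degree, and recover the degree zero theorem from it as a limit.

We first fix the notation. Identify $\cx^m$ with the polynomials in $y$ of degree less
than $m$, with basis $y^0,\dots,y^{m-1}$. For a $p$-element subset
$I\subset\{0,\dots,m-1\}$, let $y^I\in\bigwedge^p\cx^m$ be the wedge product of the
corresponding basis vectors, in increasing order. Let
\[ \cL=\{\alpha=(\alpha_1<\dots<\alpha_p)\in\z^p : \alpha_p<\alpha_1+m\}, \]
ordered componentwise. This is a distributive lattice with rank function
$|\alpha|=\sum_a(\alpha_a-a+1)$. An element $\alpha$ is determined by its set
$I(\alpha)$ of residues modulo $m$ and the integer
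$d(\alpha)=\sum_a\lfloor\alpha_a/m\rfloor$, and every pair $(I,d)$ occurs. We identify
$I$ with $(I,0)$. Then $|\alpha|=|I(\alpha)|+md(\alpha)$, and the elements with a given
$d$ are ordered in the same way as their sets of residues.

Let $\Omega^\alpha$, respectively $\Omega_\alpha$, be the Schubert variety on which the
Pl\"ucker coordinate indexed by $I$ vanishes unless $I\geqslant I(\alpha)$, respectively
unless $I\leqslant I(\alpha)$. Put $\sigma_\alpha=q^{d(\alpha)}[\Omega^\alpha]$. We write
$\circ$ for the quantum product and $\sigma_{(b)}$ for the special Schubert class of
codimension $b$. The quantum Pieri--Chevalley rule says that
$\sigma_\alpha\circ\sigma_{(1)}$ is the sum of the $\sigma_\beta$ with $\beta$ covering
$\alpha$.

A map $f:\pp^1\to X$ of degree $d$ is given, up to a scalar, by a polynomial of degree
$d$ without zeros,
\begin{equation}\label{F}
F(s)=\sum_\alpha F_\alpha\, s^{d(\alpha)}\,y^{I(\alpha)}\ \in\ \textstyle\bigwedge^p\cx^m[s],
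\end{equation}
whose values are decomposable. We call the $F_\alpha$ the \emph{Pl\"ucker coefficients}
of $f$.

\subsection{Statement of the results}
Put $v=e^{\pi\sqrt{-1}/m}$ and $\zeta=v^2$. Define the \emph{Wronskian} of $f$, or of
$F$, by
\[ \Wr(F)(t)=\sum_\alpha c_\alpha F_\alpha\,t^{|\alpha|},\qquad
c_\alpha=\prod_{a<b}\sin\frac{\pi(\alpha_b-\alpha_a)}{m}>0 . \]
Note that $c_\alpha=c_{I(\alpha)}$. If $F(t^m)=f_1\wedge\dots\wedge f_p$, with
$f_a\in\cx^m$, then the Cauchy--Binet and Vandermonde formulae give
\begin{equation}\label{caso}
\det\bigl(f_a(tv^{2j-p-1})\bigr)_{1\leqslant a,j\leqslant p}
=(2\sqrt{-1}\,t)^{\binom p2}\,\Wr(F)(t).
\end{equation}
For $t\neq0$ and $1\leqslant b\leqslant m-p$ let
\[ L_b(t)=\{h\in\cx^m : h(tv^{2j-p-b})=0 \text{ for } 1\leqslant j\leqslant p+b-1\}. \]
This subspace is real when $t$ is real, and the $p$-planes which meet it nontrivially
form a Schubert variety of class $\sigma_{(b)}$. By (\ref{caso}), the nonzero roots of
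the Wronskian of $f$ are the $t$ for which $f(t^m)$ meets $L_1(t)$.

Let $\Sigma=\{t\in\cx : |\operatorname{Im}t|<|t|\sin(\pi/m)\}$, an open double sector
containing $\re\setminus\{0\}$. Throughout, $\mu\leqslant\lambda$ are elements of $\cL$
with $d(\mu)=0$, and $N=|\lambda|-|\mu|$. We denote by $D$ the number of maximal chains
from $\mu$ to $\lambda$. It is the coefficient of $\sigma_\lambda$ in
$\sigma_\mu\circ\sigma_{(1)}^{N}$, and thus a Gromov--Witten invariant. Our main result
is the following.

\begin{thm}\label{main}
(a) Let $f:\pp^1\to X$ be a map of any degree. If its Wronskian has only real zeros,
then $f$ is defined over $\re$. More generally, this holds if the Wronskian is
proportional to a real polynomial with all zeros in the closure of $\Sigma$.

(b) If the zeros are real and nonpositive, then the nonzero Pl\"ucker coefficients of
$f$ are indexed by an interval of $\cL$, and after a common rescaling all of them are
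positive.

(c) Let $W$ be a real monic polynomial of degree $N$ with all zeros in $\Sigma$,
repeated zeros being allowed. There are exactly $D$ maps $f$ of degree $d(\lambda)$ with
$f(0)\in\Omega^\mu$, $f(\infty)\in\Omega_\lambda$ and Wronskian proportional to
$t^{|\mu|}W(t)$. All of them are real.
\end{thm}

The divisor conditions may be replaced by arbitrary special Schubert conditions.

\begin{thm}\label{special}
Let $b_1,\dots,b_r\in\{1,\dots,m-p\}$ have sum $N$, and let $\tau_1,\dots,\tau_r$ be
nonzero real numbers with distinct absolute values. There are finitely many maps $f$ of
degree $d(\lambda)$ such that
\[ f(0)\in\Omega^\mu,\qquad f(\infty)\in\Omega_\lambda,\qquad
f\bigl((-1)^{b_l-1}\tau_l^m\bigr)\cap L_{b_l}(\tau_l)\neq0\quad(1\leqslant l\leqslant r), \]
and all of them are real. If all $\tau_l<0$, their Pl\"ucker coefficients can be taken
nonnegative. For $\tau$ outside a proper algebraic subset, the number of these maps is
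the coefficient of $\sigma_\lambda$ in
$\sigma_\mu\circ\sigma_{(b_1)}\circ\dots\circ\sigma_{(b_r)}$.
\end{thm}

Both theorems follow from a formula for the solutions, valid for arbitrary complex
zeros. Let $\cP$ be the Hermitian space with an orthonormal basis consisting of the $D$
maximal chains $P$ from $\mu$ to $\lambda$. The $i$-th step of $P$ raises one entry from
a value $k_i(P)$ to $k_i(P)+1$. Put $[n]=\sin(\pi n/m)/\sin(\pi/m)$, and for
$1\leqslant i<N$ define
\begin{equation}\label{g}
g_iP=\frac{v^{n}}{[n]}\,P+\sqrt{1-\frac1{[n]^2}}\;s_iP,\qquad n=k_{i+1}(P)-k_i(P).
\end{equation}
Here $s_iP$ is obtained by performing steps $i$ and $i+1$ in the opposite order. One
always has $n\not\equiv0$ modulo $m$, and $s_iP$ is a chain exactly when
$n\not\equiv\pm1$; in the remaining cases the square root vanishes. The operators $g_i$
are unitary. For $J=\{x_1<\dots<x_j\}\subset\{1,\dots,N\}$ put
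\[ g_J=(g_j\cdots g_{x_j-1})\cdots(g_2\cdots g_{x_2-1})(g_1\cdots g_{x_1-1}), \]
where the indices increase inside each bracket and empty products are $1$. Let
$\Pi_\alpha$ be the orthogonal projection onto the span of the chains through $\alpha$.
For $\mu\leqslant\alpha\leqslant\lambda$ and $z\in\cx^N$ define
\begin{equation}\label{B}
B_\alpha(z)=\sum_{\#J=|\alpha|-|\mu|}\Bigl(\prod_{i\notin J}z_i\Bigr)\,g_J^{-1}\Pi_\alpha\, g_J .
\end{equation}
Finally, let $Z$ be the projective variety of nonzero polynomials (\ref{F}) with
decomposable values and with $F_\alpha=0$ unless $\mu\leqslant\alpha\leqslant\lambda$.
These polynomials are allowed to have zeros.

\begin{thm}\label{operators}
For every $z\in\cx^N$ the operators $B_\alpha(z)$ commute. Their joint eigenvalues are
exactly the vectors $(c_\alpha F_\alpha)_\alpha$, where $F$ runs over the points of $Z$
with $\Wr(F)=t^{|\mu|}\prod_i(t+z_i)$.
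\end{thm}

In degree zero, and for the usual Wronskian, reality is due to Eremenko and Gabrielov
\cite{EG} for $p=2$ and to \cite{MTV1} in general, and transversality is proved in
\cite{MTV2}. Positivity is due to Karp and Purbhoo \cite{KP}. They express the Pl\"ucker
coordinates by operators in the group algebra of the symmetric group, and (\ref{B}) is a
deformation of their formula. The sector $\Sigma$ is the counterpart of the strip found
in \cite{MTV3} for a discrete Wronskian, also in degree zero.

In positive degree the closest result we know is that of Sottile \cite{So}. He uses the
same Wronskian with $\prod_{a<b}(\alpha_b-\alpha_a)$, taken on residues, in place of
$c_\alpha$, and shows that all solutions are real when the zeros are real and
sufficiently widely separated. We do not know an earlier theorem covering all positions
of the zeros. Our results have two limitations. They concern the subspaces $L_b(t)$, not
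Sottile's osculating ones. Also, the Schubert conditions at points other than $0$ and
$\infty$ have to be special.

\subsection{Idea of proof}
With the equivariant parameters set to zero, the presentation in
\cite[Thm.~1.1(b)]{Mi} has the following meaning. The spectrum of the quantum cohomology
ring consists of the recurrences $\sum_{a=0}^p(-1)^ae_au_{j+p-a}=0$ whose solutions all
satisfy $u_{j+m}=(-1)^{p-1}q\,u_j$. By (\ref{caso}), a rational curve in $X$ gives a
periodic recurrence of the same order, with coefficients depending on $\zeta^jt$. We
construct such a recurrence whose coefficients are commuting operators on $\cP$. Its
singularities turn out to be apparent, so the minors formed from its solutions are
polynomials in $t$ and $z$. A symmetry in $z$ determines these polynomials from limits
in which the coefficients become constant, and this produces (\ref{B}). A degree count
shows that every curve is obtained. Reality and positivity then follow because (\ref{B})
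is a combination of orthogonal projections.

The commuting operators come from Cherednik's work on the quantum
Knizhnik--Zamolodchikov equations \cite{Ch}, and we combine them as in the Hamiltonians
of Ruijsenaars and Macdonald. Relations of this kind between spin chains and difference
equations are known as quantum--classical duality \cite{BLZZ,KSZ}. Deducing reality from
self-adjointness is the method of \cite{MTV1}; a version using Cherednik algebras appears
in \cite{GHY}.

\section{The Hecke algebra and its commuting operators}\label{hecke}
This section collects the algebraic facts used in the proof. Write
$W(t)=\prod_i(t+z_i)$. For $0\leqslant j\leqslant N$, the symbol $\lim_j$ means that we
substitute $z_i=\varepsilon^{-i}$ and $t=\varepsilon^{-j-1/2}$, and let
$\varepsilon\to0^+$.

\medskip
(A) (\textbf{Wenzl's representation} \cite{We}.) The operators (\ref{g}) satisfy the
braid relations and $(g_i-v)(g_i+v^{-1})=0$. Wenzl treats chains starting at
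$(0,\dots,p-1)$; our case follows by fixing a chain from there to $\mu$. Define
$Y_iP=\zeta^{k_i(P)}P$. A computation in the blocks spanned by $P$ and $s_iP$ shows that
$g_i$ is unitary, that $g_iY_ig_i=Y_{i+1}$, and that $g_i$ commutes with $Y_j$ for
$j\neq i,i+1$.

The space $\cP$ is irreducible under the $g_i$ and $Y_i$ together. Indeed, a chain is
determined by the residues of the $k_i(P)$, so an invariant subspace is spanned by
chains. Moreover, any two maximal chains of a finite distributive lattice are connected
by moves $P\mapsto s_iP$.

\medskip
(B) (\textbf{Commuting operators}, cf.\ \cite{Ch}.) Let $s_i$ exchange $z_i$ and
$z_{i+1}$, and put
\[ R_i(z)=\frac{z_ig_i-z_{i+1}g_i^{-1}}{z_iv-z_{i+1}v^{-1}},\qquad
\rho=Y_1g_1\cdots g_{N-1}. \]
The $R_i$ satisfy the Yang--Baxter equation and $R_i(s_iz)R_i(z)=1$. They are regular
and invertible away from $z_i=\zeta^{\pm1}z_{i+1}$, and $R_i=1$ when $z_i=z_{i+1}$. The
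relations in (A) give $\rho g_i=g_{i+1}\rho$ for $i\leqslant N-2$, and
$\rho^2g_{N-1}=g_1\rho^2$.

The group $S_N\ltimes\z^N$ is generated by $S_N$ and an element $\varpi$, subject to
$\varpi s_i=s_{i+1}\varpi$ for $i\leqslant N-2$ and $\varpi^2s_{N-1}=s_1\varpi^2$. It
acts on $z$ through $S_N$, with $\varpi z=(z_N,z_1,\dots,z_{N-1})$. Hence there is a
unique family of rational functions $C_\omega(z)$, indexed by this group, with
\[ C_{\omega\omega'}(z)=C_\omega(\omega'z)\,C_{\omega'}(z),\qquad C_{s_i}=R_i,\qquad
C_\varpi=\rho . \]
Let $H_j(z)$ be the function attached to the $j$-th basic translation
$s_{j-1}\cdots s_1\varpi s_{N-1}\cdots s_j$. Translations commute, fix $z$, and are
permuted under conjugation. So the $H_j$ commute, and
\begin{equation}\label{Hcov}
R_i(z)H_j(z)=H_{s_i(j)}(s_iz)R_i(z).
\end{equation}
Let $\cA$ be the commutative $\cx(z)$-algebra generated by the $H_j$. For
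$J\subset\{1,\dots,N\}$ put
\[ \widehat H_J=\prod_{j\in J,\ l\notin J}\frac{z_jv-z_lv^{-1}}{z_j-z_l}\ \prod_{j\in J}H_j\ \in\cA. \]

\begin{lemma}\label{HJ}
(i) $\widehat H_J$ is a product of $\rho^{\#J}$ and one factor of the form
$(z_jg_i-z_lg_i^{-1})/(z_j-z_l)$ for each pair $j\in J$, $l\notin J$. If $i\in J$ and
$i+1\notin J$, the rightmost factor can be taken to be
$(z_ig_i-z_{i+1}g_i^{-1})/(z_i-z_{i+1})$.

(ii) For $z_i=\varepsilon^{-i}$ and $\varepsilon\to0$, we have
$H_j\to v^{N+1-2j}Y_j$ and $\widehat H_J\to\prod_{j\in J}Y_j$.
\end{lemma}
\begin{proof}
(i) The translation by the indicator vector of $J$ can be carried out in three stages.
Move the entries in $J$ to the right end, keeping their order; apply $\varpi^{\#J}$; then
move these entries to the right until they return to their places. Each $j\in J$ passes
each $l\notin J$ exactly once, from left to right. If $i\in J$ and $i+1\notin J$, the
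first move may be $s_i$.

(ii) In $H_j$, a factor in which $z_j$ passes $z_l$ tends to $vg_i^{-1}$ if $l>j$, and to
$v^{-1}g_i$ if $l<j$. So the limit of $H_j$ is
$v^{N+1-2j}g_{j-1}\cdots g_1\rho\, g_{N-1}^{-1}\cdots g_j^{-1}=v^{N+1-2j}Y_j$. The scalar
factor in $\widehat H_J$ tends to $\prod_{j\in J}v^{2j-N-1}$.
\end{proof}

(C) (\textbf{Covariant polynomials}.) An operator valued rational function $A(z)$ is
called \emph{covariant} if $R_i(z)A(z)=A(s_iz)R_i(z)$ for all $i$. Covariant functions
form an algebra, which contains the symmetric scalar functions. A covariant function
$A(t,z)$ is called \emph{admissible} if it is a homogeneous polynomial of degree $N$ in
$(t,z)$, of degree at most one in each $z_i$.

\begin{lemma}\label{adm}
Let $A$ be admissible, and let $\phi$ be a scalar function on the interval
$[\mu,\lambda]$. Suppose that
$\lim_j A/W=\sum_{|\alpha|=|\mu|+j}\phi(\alpha)\Pi_\alpha$ for all $j$. Then
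\[ A=\sum_\alpha\phi(\alpha)\,B_\alpha(z)\,t^{|\alpha|-|\mu|}. \]
\end{lemma}
\begin{proof}
Write $A=\sum_JA_J\,t^{\#J}\prod_{i\notin J}z_i$. Then $\lim_jA/W=A_{\{1,\dots,j\}}$. In
the identity
\begin{equation}\label{cov}
(z_ig_i-z_{i+1}g_i^{-1})A(z)=A(s_iz)(z_ig_i-z_{i+1}g_i^{-1}),
\end{equation}
compare the terms which contain $z_{i+1}^2$ and do not contain $z_i$. This gives
$A_{s_iJ}=g_i^{-1}A_Jg_i$ whenever $i\in J$ and $i+1\notin J$. Iterating, we obtain
$A_J=g_J^{-1}A_{\{1,\dots,\#J\}}\,g_J$.
\end{proof}

\section{Rational curves in the Grassmannian}\label{curves}
The variety $Z$ is a skew quantum Schubert variety in the sense of Sottile and Sturmfels.
We use two of their results; the degree formula goes back to Ravi, Rosenthal and Wang
\cite{RRW}.

\begin{prop}[\cite{SS}]\label{SS}
(i) Let $\alpha,\beta\in\cL$ be incomparable. On the polynomials (\ref{F}) with
decomposable values, $F_\alpha F_\beta$ is a linear combination of products
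$F_\gamma F_\delta$ with $\gamma<\alpha,\beta<\delta$.

(ii) $Z$ is irreducible, of dimension $N$ and degree $D$.
\end{prop}

By (i), a minimal element of the support $\{\alpha:F_\alpha\neq0\}$ is comparable to
every other element of the support, and so is a maximal one. Thus the support has a least
and a greatest element. They give the lowest and the highest term of $\Wr(F)$. This has
three consequences.

First, $\Wr(F)\neq0$. So $F\mapsto t^{-|\mu|}\Wr(F)$ is a linear projection
$Z\to\pp^N$ without base points, and it is finite of degree $D$. Since $Z$ is irreducible
and $\pp^N$ is smooth, it is also an open map.

Second, a map of degree $d(\lambda)$ lies in $Z$ if and only if $f(0)\in\Omega^\mu$ and
$f(\infty)\in\Omega_\lambda$.

Third, every map $f$ lies in $Z$ for a unique pair $\mu,\lambda$ with
$F_\mu F_\lambda\neq0$.

Let $Z^\circ\subset Z$ be the open set where $F_\mu F_\lambda\neq0$ and $F(s)$ has no
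zeros. It consists of the maps of degree $d(\lambda)$ which send $0$ and $\infty$ into
two Schubert cells, taken for opposite flags. The space of all maps of a given degree is
smooth, and a general pair of flags is conjugate to a pair of opposite flags. Hence
$Z^\circ$ is smooth, by Kleiman's transversality theorem.

\begin{lemma}\label{nobase}
Let $F\in Z$ and $\Wr(F)=t^{|\mu|}W(t)$, where $\deg W=N$. If there is no $s_0\in\cx$
such that $W$ vanishes at all $m$-th roots of $s_0$, then $F\in Z^\circ$.
\end{lemma}
\begin{proof}
We have $W(0)\neq0$ and $\deg W=N$, so $F_\mu F_\lambda\neq0$. If $F(s_0)=0$, then
$s_0\neq0$, and $\Wr(F)(t)=\sum_Ic_It^{|I|}F_I(t^m)$ vanishes whenever $t^m=s_0$. Here
$F_I(s)$ is the coefficient of $y^I$ in $F(s)$.
\end{proof}

The next lemma is well known (cf.\ \cite{KS}); we include the proof.

\begin{lemma}\label{etale}
Let $\varphi:U\to\cx^N$ be a finite map of irreducible affine varieties of dimension $N$,
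defined over $\re$. Let $x\in U$ be a smooth point with $\varphi(x)$ real. If the fibres
over all real points near $\varphi(x)$ consist of real points, then $\varphi$ is \'etale
at $x$.
\end{lemma}
\begin{proof}
Let $\eta\in\re^N$ be nonzero. The preimage of the line $\varphi(x)+\cx\eta$ contains a
curve through $x$. Parametrize a branch of it as $x(u)=\sum a_ju^j$, with
$\varphi(x(u))=\varphi(x)+u^e\eta$. The point $x(u)$ is real whenever $u^e$ is real and
small. So both $a_j$ and $a_je^{\pi\sqrt{-1}j/e}$ are real, which forces $a_j=0$ unless
$e$ divides $j$. Thus $x(u)$ is a holomorphic function of $u^e$, and $\eta$ lies in the
image of $d\varphi_x$. As $\eta$ was arbitrary, $d\varphi_x$ is surjective.
\end{proof}

\section{Proof of Theorem \ref{operators}}\label{proof}
We begin by constructing the coefficients of the recurrence. Let
$e_a(\zeta^\alpha)$ be the $a$-th elementary symmetric function of
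$\zeta^{\alpha_1},\dots,\zeta^{\alpha_p}$. For $0\leqslant a\leqslant p$ put
\[ T_a(t)=\sum_\alpha e_a(\zeta^\alpha)\,B_\alpha(z)\,t^{|\alpha|-|\mu|}. \]
The projections $\Pi_\alpha$ of a given rank add up to the identity. Therefore
\begin{equation}\label{T0}
T_0(t)=W(t),\qquad T_p(t)=\zeta^{\mu_1+\dots+\mu_p}\,W(\zeta t).
\end{equation}

\begin{prop}\label{T}
The $T_a(t)$ are admissible and belong to $\cA[t]$. For each $i$ there is an element
$\kappa_i\in\cA$ such that
\begin{equation}\label{app}
T_a(-z_i)=\kappa_i\,T_{a-1}(-z_i/\zeta)\qquad(1\leqslant a\leqslant p).
\end{equation}
\end{prop}
\begin{proof}
Consider the element of $\cA[t,w]$ given by
\begin{equation}\label{S}
S(t,w)=\sum_J(-w)^{\#J}\,\widehat H_J\prod_{j\in J}(\zeta t+z_j)\prod_{l\notin J}(t+z_l).
\end{equation}

{\it Admissibility.} By (\ref{Hcov}), $S$ is covariant. By Lemma \ref{HJ}(i), it is
homogeneous of degree $N$ in $(t,z)$, it grows at most linearly in each $z_i$, and its
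only possible poles are simple poles along the divisors $z_j=z_l$. Multiply the
covariance identity by $z_i-z_{i+1}$ and restrict it to $z_i=z_{i+1}$, where $R_i=1$. We
find that the residue of $S$ along this divisor equals its own negative, so it vanishes.
For $\omega\in S_N$ we have $S(z)=C_\omega(z)^{-1}S(\omega z)C_\omega(z)$, and
$C_\omega$ is regular and invertible at a general point of any divisor $z_j=z_l$. Hence
$S$ has no poles, and it is admissible for each $w$.

{\it Identification.} By Lemma \ref{HJ}(ii),
\[ \lim\nolimits_j S/W=\prod_{i\leqslant j}(1-w\zeta Y_i)\prod_{i>j}(1-wY_i). \]
The operator $\chi(w)=\prod_{i}(1-wY_i)$ is a scalar, because the multiset of the
$k_i(P)$ does not depend on $P$. Put $E_\alpha(w)=\prod_a(1-w\zeta^{\alpha_a})$. On a
chain which reaches $\alpha$ after $j$ steps, the product
$\prod_{i\leqslant j}(1-w\zeta Y_i)/(1-wY_i)$ telescopes to $E_\alpha(w)/E_\mu(w)$. Lemma
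\ref{adm} now gives
\begin{equation}\label{ST}
\frac{E_\mu(w)}{\chi(w)}\,S(t,w)=\sum_{a=0}^p(-w)^a\,T_a(t).
\end{equation}
This proves the first assertion.

{\it The relation (\ref{app}).} At $t=-z_i$ only the subsets $J\cup\{i\}$, with
$i\notin J$, contribute to (\ref{S}). At $t=-z_i/\zeta$ only the subsets $J$ with
$i\notin J$ contribute. For such a $J$ put
\[ M_J=(-wv)^{\#J}\prod_{j\in J,\ l\notin J\cup\{i\}}\frac{z_jv-z_lv^{-1}}{z_j-z_l}\
\prod_{j\in J}H_j . \]
The two contributions are, respectively,
\[ -wH_iM_J\,v^{1-N}(1-\zeta)z_i\prod_{l\neq i}(z_l-\zeta z_i)
\qquad\text{and}\qquad M_J\,(1-\zeta^{-1})z_i\prod_{l\neq i}(z_l-\zeta^{-1}z_i). \]
Hence $S(-z_i,w)=-w\kappa_i\,S(-z_i/\zeta,w)$, where
\[ \kappa_i=-\zeta v^{1-N}H_i\prod_{l\neq i}\frac{z_l-\zeta z_i}{z_l-\zeta^{-1}z_i}. \]
Together with (\ref{ST}), this gives (\ref{app}).
\end{proof}

Let $u_0,\dots,u_{p-1}$ be the standard basis of the free module of rank $p$ over the
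commutative ring $\cA\otimes_{\cx(z)}\cx(t,z)$. Extend it to a sequence
$(u_j)_{j\in\z}$ by the recurrence
\begin{equation}\label{rec}
\sum_{a=0}^p(-1)^a\,T_a(\zeta^jt)\,u_{j+p-a}=0\qquad(j\in\z).
\end{equation}
This is possible by (\ref{T0}). For a sequence of integers $I=(i_1<\dots<i_p)$ put
\[ \Delta_I(t)=W(t)\det(u_{i_1},\dots,u_{i_p}). \]
From (\ref{rec}) and (\ref{T0}) we get
\begin{equation}\label{windows}
\Delta_{(j,\dots,j+p-1)}(t)=\zeta^{j(\mu_1+\dots+\mu_p)}\,W(\zeta^jt),\qquad
\Delta_{\{0,\dots,p\}\setminus\{p-a\}}(t)=T_a(t).
\end{equation}

\begin{prop}\label{minors}
For $I\subset\{0,\dots,m-1\}$ we have
\begin{equation}\label{Delta}
\Delta_I(t)=\sum_\alpha
\frac{\det(\zeta^{\alpha_ai_b})_{1\leqslant a,b\leqslant p}}
{\det(\zeta^{\alpha_a(b-1)})_{1\leqslant a,b\leqslant p}}\;B_\alpha(z)\,t^{|\alpha|-|\mu|}.
\end{equation}
\end{prop}
\begin{proof}
The quotient $\Delta_I/W$ is a polynomial in the ratios $T_a(\zeta^jt)/W(\zeta^jt)$. So
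$\Delta_I$ is covariant and homogeneous of degree $N$, and it grows at most linearly in
each $z_i$. Its only possible poles are along the divisors $\zeta^nt+z_i=0$.

\medskip\noindent{\bf Claim.} $\Delta_I$ has no pole along $\zeta^nt+z_i=0$.

\medskip\noindent{\it Proof of the Claim.}
Let $\mathcal O\supset\cx(z)$ be the local ring of $\cx[t,z]$ at this divisor, and put
$\mathcal O'=\cA\otimes_{\cx(z)}\mathcal O$. The element $W(\zeta^jt)$ is a uniformizer
of $\mathcal O$ if $j\equiv n$ modulo $m$, and a unit otherwise. Choose $j_0\leqslant0$
with $j_0\not\equiv n$, and let $M$ be the $\mathcal O'$-span of
$u_{j_0},\dots,u_{j_0+p-1}$.

We show by induction on $j\geqslant j_0$ that $u_{j+p}\in M$. If $j\not\equiv n$, this
follows from (\ref{rec}). If $j\equiv n$, then $j>j_0$. Put $t'=\zeta^jt$, and add to
(\ref{rec}) the preceding equation of the recurrence, multiplied by $\kappa_i$:
\[ W(t')\,u_{j+p}+\sum_{a=1}^p(-1)^a\bigl(T_a(t')-\kappa_iT_{a-1}(t'/\zeta)\bigr)u_{j+p-a}
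+(-1)^p\kappa_iT_p(t'/\zeta)\,u_{j-1}=0 . \]
By (\ref{app}) and (\ref{T0}), the coefficients of $u_{j-1},\dots,u_{j+p-1}$ are
divisible by $t'+z_i$ in $\mathcal O'$. Hence $u_{j+p}\in M$.

It follows that $\Delta_I$ is an $\mathcal O'$-multiple of
$\Delta_{(j_0,\dots,j_0+p-1)}$, which is a unit by (\ref{windows}). This proves the Claim.

\medskip
Thus $\Delta_I$ is admissible, and it remains to compute its limits. For every $n$,
\[ \lim\nolimits_j\frac{T_a(\zeta^nt)}{W(\zeta^nt)}
=\sum_{|\alpha|=|\mu|+j}e_a(\zeta^\alpha)\,\Pi_\alpha . \]
So on the image of $\Pi_\alpha$ the recurrence (\ref{rec}) tends to a recurrence with
constant coefficients, whose characteristic roots are the distinct numbers
$\zeta^{\alpha_a}$. Its solutions are spanned by the sequences
$(\zeta^{\alpha_an})_n$. Therefore $\lim_j\Delta_I/W$ acts on this image by the ratio of
determinants in (\ref{Delta}). Now apply Lemma \ref{adm}.
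\end{proof}

\begin{proof}[Proof of Theorem \ref{operators}]
Put
\[ \widehat F(s)=\sum_\alpha c_\alpha^{-1}B_\alpha(z)\,s^{d(\alpha)}y^{I(\alpha)}
=\sum_K\widehat F_K(s)\,y^K . \]

{\it Pl\"ucker relations.} The ratio of determinants in (\ref{Delta}) does not change if
$\alpha$ is replaced by $K=I(\alpha)=(k_1<\dots<k_p)$. Its denominator then becomes
$(2\sqrt{-1})^{\binom p2}v^{(p-1)(k_1+\dots+k_p)}c_K$. So (\ref{Delta}) can be written as
\begin{equation}\label{fourier}
(2\sqrt{-1}\,t)^{\binom p2}\,t^{|\mu|}\,\Delta_I(t)
=\sum_K\widehat F_K(t^m)\,\det\bigl((tv^{1-p}\zeta^{i_b})^{k_a}\bigr)_{1\leqslant a,b\leqslant p}.
\end{equation}
The right side is the result of applying to $\widehat F(t^m)$ the $p$-th exterior power
of the Vandermonde matrix $\bigl((tv^{1-p}\zeta^i)^k\bigr)_{0\leqslant i,k<m}$, which is
invertible over $\cx(t)$. Solving for $\widehat F$ shows that the $B_\alpha$ are
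covariant and belong to $\cA$. In particular they commute with each other and with the
$H_j$. The $\Delta_I$ are, up to a common factor, the maximal minors of a matrix over a
commutative ring. So they satisfy the Pl\"ucker relations, and hence $\widehat F(s)$ does
too. The commutation relations among the $B_\alpha$ and the Pl\"ucker relations are
polynomial in $z$, so they hold for every $z\in\cx^N$.

By (\ref{T0}) we have $\Wr(\widehat F)=t^{|\mu|}W(t)$. Thus each joint eigenvalue of the
$B_\alpha(z)$ gives a point of $Z$ with this Wronskian.

{\it All solutions occur.} Let $|\alpha|=|\mu|+j$. For $z_i=\varepsilon^{-i}$ and
$\varepsilon\to0$, the operator $B_\alpha/(z_{j+1}\cdots z_N)$ tends to $\Pi_\alpha$. The
joint spectrum of the $\Pi_\alpha$ is simple. So for general $z$ there are $D$ distinct
joint eigenvalues. By \S\ref{curves}, the fibre of $Z\to\pp^N$ has at most $D$ points, so
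the eigenvalues fill it. For arbitrary $z$, each point of the fibre is a limit of points
of general fibres, because $Z\to\pp^N$ is open. A limit of joint eigenvalues is a joint
eigenvalue, and this finishes the proof.
\end{proof}

\section{Reality and positivity}\label{real}

\begin{proof}[Proof of Theorem \ref{main}]
In (a) and (b), choose $\mu$ and $\lambda$ so that $F\in Z$ and $F_\mu F_\lambda\neq0$.
Rescale $F$ so that $\Wr(F)=t^{|\mu|}\prod(t+z_i)$. Then all $z_i$ are nonzero. By Theorem
\ref{operators}, $c_\alpha F_\alpha$ is an eigenvalue of $B_\alpha(z)$.

(a) The $g_i$ are unitary, so (\ref{B}) gives $B_\alpha(z)^*=B_\alpha(\bar z)$. This
settles the case of real zeros. Suppose next that the polynomial is real and its zeros lie
in $\Sigma$. Order them so that the nonreal ones form adjacent pairs
$z_{i+1}=\bar z_i$. For such a pair, with $\theta=\arg z_i$, the operator $R_i(z)$ acts on
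the two orthogonal eigenspaces of $g_i$ by
\[ 1\qquad\text{and}\qquad\frac{\sin(\pi/m-\theta)}{\sin(\pi/m+\theta)}. \]
The second number is positive, since $\sin^2\theta<\sin^2(\pi/m)$. The operators $R_i(z)$
of different pairs commute, so their product $G$ is positive definite. By covariance,
\[ G\,B_\alpha(z)=B_\alpha(\bar z)\,G=B_\alpha(z)^*\,G . \]
So $B_\alpha(z)$ is self-adjoint for the inner product defined by $G$, and its eigenvalues
are real. They remain real for zeros in the closure of $\Sigma$, by continuity.

(b) Now all $z_i$ are positive, and $B_\alpha(z)$ is a positive combination of orthogonal
projections. Its kernel $K$ is the intersection of the kernels of these projections, so it
does not depend on $z\in\re_{>0}^N$. By covariance, $K$ is stable under $R_i(z)$ for all
such $z$, hence under $g_i$. It is stable under the $H_j(z)$, hence under the $Y_j$ by
Lemma \ref{HJ}(ii). Since $\Pi_\alpha\neq0$, irreducibility gives $K=0$. So $B_\alpha(z)$
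is positive definite, and $F_\alpha>0$ for all $\mu\leqslant\alpha\leqslant\lambda$.

(c) Each half of $\Sigma$ contains at most one $m$-th root of a given number, and
$m\geqslant3$. So by Lemma \ref{nobase} the fibre of $Z$ over $W$ lies in $Z^\circ$, and it
is the set of maps in the statement. Real monic polynomials with zeros in $\Sigma$ form an
open subset of $\re^N$, and the proof of (a) shows that the fibres over this set are real.
By Lemma \ref{etale}, the map $Z\to\pp^N$ is \'etale at each point of the fibre over $W$.
Hence this fibre has exactly $D$ points.
\end{proof}

\begin{cor}\label{simple}
If $z_1,\dots,z_N$ are real and nonzero, the joint spectrum of the $B_\alpha(z)$ is
simple. Thus $\cP$ is the orthogonal direct sum of lines indexed by the $D$ curves with
Wronskian $t^{|\mu|}\prod(t+z_i)$.
\end{cor}

{\it Remarks:} 1. The dimension of $\cP$ is a fusion coefficient of $\mathfrak{sl}_p$ at
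level $m-p$ (cf.\ \cite{GW}). For these problems, Corollary \ref{simple} therefore refines
the equality of fusion coefficients and Gromov--Witten invariants \cite{Wi} to a bijection
between curves and eigenlines.

2. The sector cannot be enlarged in general. In $Gr(2,4)$ take $\mu=(0,2)$ and
$\lambda=(1,3)$. The Pl\"ucker relation gives $B_{03}B_{12}=z_1z_2/2$, while
$B_{03}+B_{12}=z_1+z_2$. The discriminant is $z_1^2+z_2^2$. For $z_2=\bar z_1$ it is
negative exactly when $z_1$ is outside the closure of $\Sigma$.

3. Fix $\mu$ and $\lambda$ and let $m\to\infty$. For $m>\lambda_p$ the variety $Z$ is a
Richardson variety which does not depend on $m$. The numbers
$(m/\pi)^{\binom p2}c_\alpha$ tend to $\prod_{a<b}(\alpha_b-\alpha_a)$, so our Wronskian
tends to the usual one, and (\ref{g}) tends to Young's orthogonal form. The Pl\"ucker
relations pass to the limit, and the last paragraph of \S\ref{proof} applies unchanged.
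This recovers the eigenvalue description and positivity of \cite{KP}, and with them the
theorem of \cite{MTV1}.

\subsection{Special Schubert conditions}
We now prove Theorem \ref{special}. Denote by $D'$ the coefficient of $\sigma_\lambda$ in
$\sigma_\mu\circ\sigma_{(b_1)}\circ\dots\circ\sigma_{(b_r)}$. We use two results of
Bertram \cite{Be}. First, $D'$ is the number of solutions when the Schubert varieties are
replaced by general translates. Second, the quantum Pieri rule holds; in the form given
in \cite{Po}, it says that $\sigma_\alpha\circ\sigma_{(b)}$ is the sum of the
$\sigma_\beta$ with $|\beta|=|\alpha|+b$ and
\begin{equation}\label{strip}
\alpha_1\leqslant\beta_1<\alpha_2\leqslant\beta_2<\dots<\alpha_p\leqslant\beta_p<\alpha_1+m .
\end{equation}

Divide $\{1,\dots,N\}$ into consecutive blocks of sizes $b_1,\dots,b_r$. Call $i$
\emph{interior} if $i$ and $i+1$ lie in the same block. Let $\cP'\subset\cP$ be the
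subspace on which $g_i=v$ for all interior $i$.

\begin{lemma}[cf.\ \cite{GW}]\label{fused}
$\cP'$ is a direct sum of $D'$ lines. They are distinguished by the elements of $\cL$
which a chain reaches at the ends of the blocks.
\end{lemma}
\begin{proof}
It is enough to treat one block, leading from $\alpha$ to $\beta$. Let $\sum x_PP$ be a
vector on which all $g_i$ act by $v$. With $n$ as in (\ref{g}), this condition says that
$x_P=0$ if $n\equiv-1$, and that
\[ x_{s_iP}=\xi(n)\,x_P\quad\text{if } n\not\equiv\pm1,\qquad\text{where }\
\xi(n)=\frac{v-v^n/[n]}{\sqrt{1-1/[n]^2}} . \]
One checks that $\xi(n)\xi(-n)=1$. Since the chains are connected by the moves $s_i$, the
space of such vectors has dimension at most one. If (\ref{strip}) fails, then in some
chain an entry moves into the position vacated (modulo $m$) at the previous step. For
this pair of steps $n\equiv-1$, so the space is zero. If (\ref{strip}) holds, this never
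happens. We then fix one chain, and obtain a solution by taking $x_P$ to be the product
of the factors $\xi(n)$ over the pairs of steps whose order in $P$ differs from their
order in the fixed chain.
\end{proof}

\begin{proof}[Proof of Theorem \ref{special}]
Let the variables $z_i$ in the $l$-th block be $-\tau_lv^{2j-b_l-1}$, for
$j=1,\dots,b_l$ in this order. These $N$ numbers are distinct, and $z_{i+1}=\zeta z_i$
for interior $i$. If $t=-z_i$ and $i$ is in the $l$-th block, then
$t^m=(-1)^{b_l-1}\tau_l^m$ and $L_{b_l}(\tau_l)\subset L_1(t)$. So every solution has
Wronskian proportional to $t^{|\mu|}W(t)$. In particular there are finitely many
solutions. By Lemma \ref{nobase}, the whole fibre of $Z$ over $W$ lies in $Z^\circ$.

{\it Reality on $\cP'$.} For interior $i$, the kernel of $z_ig_i-z_{i+1}g_i^{-1}$ is the
$v$-eigenspace of $g_i$. By (\ref{cov}), $B_\alpha(z)$ preserves it, and so it preserves
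$\cP'$. Let $\Pi'$ be the orthogonal projection onto $\cP'$, and put
$A_J=g_J^{-1}\Pi_\alpha g_J$. As in the proof of Lemma \ref{adm}, we have
$A_{s_iJ}=g_i^{-1}A_Jg_i$ for $i\in J$, $i+1\notin J$. Moreover
$g_i\Pi'=\Pi'g_i=v\Pi'$ for interior $i$. So the positive semidefinite operator
$\Pi'A_J\Pi'$ depends only on the number of elements of $J$ in each block.

When we collect terms in (\ref{B}), the coefficients become products of elementary
symmetric functions of the blocks. The $k$-th such function of the $l$-th block is
\[ (-\tau_l)^k\,\frac{[b_l][b_l-1]\cdots[b_l-k+1]}{[k][k-1]\cdots[1]} . \]
It is real, and it is positive if $\tau_l<0$. Hence $B_\alpha(z)$ is self-adjoint on
$\cP'$, and positive semidefinite there if all $\tau_l<0$.

{\it The eigenvalues on $\cP'$ are solutions.} Let $f$ be the map given by a joint
eigenvalue on $\cP'$. Let $i$ be interior and put $t_0=-z_i$, so that
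$\zeta t_0=-z_{i+1}$. Only subsets $J$ with $i\in J$ and $i+1\notin J$ contribute to
$S(t_0,w)$. By Lemma \ref{HJ}(i), the operator $\widehat H_J$ vanishes on $\cP'$ for each
of them. By (\ref{ST}), all $T_a(t_0)$ vanish on $\cP'$.

By (\ref{windows}) and (\ref{fourier}), this means that evaluation at the $p+1$ points
$t_0v^{1-p}\zeta^j$, $0\leqslant j\leqslant p$, is not injective on $V=f(t_0^m)$. That is,
$V\cap L_1(t_0)\cap L_1(\zeta t_0)\neq0$. On the other hand, the zeros of $W$ are simple.
So the matrix in (\ref{caso}) has corank exactly one at each of them, and
$V\cap L_1(t_0)$ and $V\cap L_1(\zeta t_0)$ are lines. These two lines must be equal.
Applying this to all interior $i$ in the $l$-th block, we find a line in $V$ which is
contained in $L_1(-z_i)$ for every $i$ in the block. The intersection of these subspaces
is $L_{b_l}(\tau_l)$. Thus $f$ is a solution.

{\it All solutions occur.} Let $|\tau_1|\ll\dots\ll|\tau_r|$, and let
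$j=|\alpha|-|\mu|$ be the end of a block. Then $B_\alpha/(z_{j+1}\cdots z_N)$ tends to
$\Pi_\alpha$. By Lemma \ref{fused}, the joint spectrum on $\cP'$ is therefore simple for
$\tau$ outside a proper algebraic subset. For such $\tau$ we have found $D'$ solutions.
There are no others, because isolated solutions persist when the Schubert varieties are
replaced by nearby general translates. This proves the theorem for general $\tau$.

Finally, let $\tau$ vary over complex values, and consider the pairs $(f,\tau)$ such that
$f$ is a solution. They form a subset of the smooth variety $Z^\circ\times(\cx^*)^r$
defined by degeneracy conditions of total codimension at most $N$. So each component has
dimension at least $r$. Where the $|\tau_l|$ are distinct, the projection to $\tau$ has
finite fibres, and hence it is open. Every solution for a real $\tau$ is therefore a limit
of solutions for general real $\tau$. Reality and nonnegativity pass to the limit.
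\end{proof}

\end{document}
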